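\documentclass[11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{defn}{Definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\En}{{\cal E}}
\newcommand{\Cl}{{\cal C}}
\newcommand{\Vis}{{\cal V}}
\newcommand{\half}{\tfrac12}

\title{The speed of biased random walk near the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the order of magnitude of the speed of biased random walk on the infinite cluster of site percolation on the triangular lattice, uniformly as $p\downarrow 1/2$. Up to any fixed fraction of the critical bias, the speed is comparable to the bias times the diffusion constant of the unbiased walk. As a consequence, we express the critical exponent of the maximal speed in terms of the resistance exponent.
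\end{abstract}

\section{Introduction}
Barma and Dhar \cite{BD} proposed biased random walk on a percolation cluster as a model for a particle driven through a disordered medium. We study it close to the percolation threshold.

Represent the triangular lattice as $\Z^2$, with edges in the directions $(1,0)$, $(0,1)$ and $(1,-1)$, and call $x_1$ the {\bf level} of the site $x$. Under $P_p$, sites are open independently with probability $p\in(\half,\frac34]$. Let $\Cl$ be the infinite cluster. For a bias $b>0$, give each edge $\{x,y\}$ between open sites the conductance
\[
e^{b(x_1+y_1)/2},
\]
and let $Z_t=(X_t,Y_t)$ be the random walk on this network, started at the origin. We write $\PP$ for the joint law of the configuration and the walk. Almost sure statements about the walk are made on the event $\{0\in\Cl\}$.

Let $\theta=P_p(0\in\Cl)$, let $L=L(p)$ be Kesten's correlation length, and let $D=D(p)$ be the diffusion constant of the unbiased walk on $\Cl$. Put
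\[
\kappa=-\lim_{n\to\infty}\frac1n\log\max_y P_p\big(\text{a closed path joins $0$ to }(n,y)\big),
\qquad b_c=2\kappa .
\]
Then $b_c\asymp1/L$. Here and below, the constants in $\asymp$, as well as $c$ and $C$, depend neither on $p$ nor on $b$. The following is our main theorem.

\begin{thm}\label{main}
For $p\in(\half,\frac34]$ and $b\ne b_c$, the ratio $X_t/t$ converges almost surely to a constant $v(p,b)$. For every $\varepsilon\in(0,1)$ there is $c_\varepsilon>0$, independent of $p$ and $b$, such that
\begin{align*}
v(p,b)&\ge c_\varepsilon\, b\,D(p) &&\text{if } b\le(1-\varepsilon)b_c,\\
v(p,b)&\le C\, b\,D(p) &&\text{if } b<b_c,\\
v(p,b)&=0&&\text{if } b>b_c .
\end{align*}
\end{thm}

So linear response gives the correct order of the speed from zero bias up to any fixed fraction of the critical bias, however close $p$ is to $\half$. We also identify $D$. Let $\rho(n)=n^{\zeta+o(1)}$ be the order of the resistance across a critical cluster of diameter $n$ (see Fact \ref{dmmy}), and let $\sigma(p)$ be the conductivity.

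\begin{thm}\label{cond}
For $p\in(\half,\frac34]$, we have $\sigma(p)\asymp1/\rho(L)$ and $D(p)\asymp1/(\theta\rho(L))$.
\end{thm}

Since $L=(p-\half)^{-4/3+o(1)}$ and $\theta=(p-\half)^{5/36+o(1)}$, the two theorems have the following consequence.

\begin{cor}
As $p\downarrow\half$,
\[
\sup_{b\neq b_c} v(p,b)\asymp\frac1{L\,\theta\,\rho(L)}=(p-\half)^{\frac43(1+\zeta)-\frac5{36}+o(1)} .
\]
Every bias that achieves half of this supremum is of order $1/L$.
\end{cor}

Berger, Gantert and Peres \cite{BGP} and Sznitman \cite{Sz} proved that the speed on a supercritical bond percolation cluster is positive for small bias and zero for large bias. It is also shown in \cite{BGP} that, on $\Z^2$, the zero speed region reaches down to arbitrarily small biases as $p\downarrow p_c$. Fribergh and Hammond \cite{FH} proved that the transition is sharp. They found the planar formula for the critical bias, and remarked that their arguments extend to the triangular lattice and give $b_c=(p-\half)^{4/3+o(1)}$. Thus the existence of $v$ and the location of the transition are not new, although we include short proofs for our lattice. These works keep $p$ fixed and do not estimate the size of the speed as $p\downarrow p_c$. The new content of Theorem \ref{main} is the pair of matching uniform bounds.

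For the unbiased walk, Gu, Hutchcroft and Li \cite{GHL} recently proved that $D(p)\asymp(p-p_c)^2$ in high dimensions. In the plane, \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} obtained the scaling limit of the resistance metric at $p=\half$. We use their theorem as an input, which is why we work on the triangular lattice. We treat only one direction of the bias, and our $c_\varepsilon$ degenerates as $\varepsilon\to0$. We do not prove the following sharper statement.

\begin{conjecture}
Uniformly in $p\in(\half,\frac34]$ and $b>0$, $v(p,b)\asymp bD(p)(1-b/b_c)_+$.
\end{conjecture}

The proof has two parts. Sections \ref{known} and \ref{critical} collect known estimates and some of their consequences. In Section \ref{below} we show that resistances below the scale $L$ have the same order as at criticality, by closing sites one at a time and repairing currents locally. Controlling a change of $p$ by counting pivotal sites is Kesten's idea \cite{K87}, and a differential inequality for conductances also appears in \cite{GHL}. Section \ref{renorm} passes to larger scales and proves Theorem \ref{cond}.

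The second part concerns the walk. Section \ref{traps} bounds the cost of leaving a trap, using the picture from \cite{FH} of a planar trap bounded by two closed arms. In Section \ref{apriori}, an entropy inequality for the Green function bounds the number of boxes that the walk visits. This takes the place of the dynamic renormalization of \cite{FH}, and it is uniform in $p$. The three assertions of Theorem \ref{main} are proved in Sections \ref{lower}, \ref{upper} and \ref{zero}.

\section{Notation and known estimates}\label{known}
Distances and diameters refer to the supremum norm, and $\Lambda_r(z)$ is the ball of radius $r$ around $z$. A box of side $n$ is a translate of $[0,n)^2$, and $\alpha Q$ is the box concentric with $Q$ and $\alpha$ times as large. Scales are powers of two, and we ignore rounding. We fix a large $n_0$, use trivial bounds at scales below $n_0$, and round $L$ up to a power of two that is at least $n_0$. Unless stated otherwise, $Q$ has side $n$. A {\bf grid box} of side $m$ has its corner in $\frac m4\Z^2$.

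We write $R_A$ for effective resistance in the open subgraph of $A$, with unit conductances. The corresponding energy of a function or flow $u$ is $\En(u;A)$. The energy with the biased conductances is $\En_b(u;A)$. We omit $A$ when it is the whole plane. Recall that
\begin{equation}\label{osc}
|u(x)-u(y)|^2\le R_A(x,y)\,\En(u;A).
\end{equation}

Let $\pi_1(r)$ and $\pi_4(r)$ be the critical probabilities of one arm and of four alternating arms to distance $r$. Their exponents are $5/48$ and $5/4$ \cite{LSW,SW}. We use the following standard results of near-critical theory \cite{K87,Nolin}.

\begin{fact}\label{perc}
{\rm (a)} At scales up to $L$, and uniformly in $t\in[\half,p]$, the RSW bounds hold under $P_t$ for both colours, and arm probabilities are quasi-multiplicative and comparable to the critical ones.

{\rm (b)} For $m\le n$, the $P_p$--probability that $Q$ contains a closed path of diameter at least $m$ is at most $C(n/m)^2e^{-cm/L}$.

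{\rm (c)} $\theta\asymp\pi_1(L)$ and $(p-\half)L^2\pi_4(L)\asymp1$. Hence $(p-\half)r^2\pi_4(r)\le C(r/L)^{1/2}$ for $r\le L$.

{\rm (d)} For $j\in\{1,4\}$, $r\le L$ and $t\in[\half,p]$, the number of sites in a box of side $8r$ with $j$ arms to distance $r$ has $L^q(P_t)$--norm at most $C_qr^2\pi_j(r)$.

{\rm (e)} For a box $B$, ${\rm Var}\,|\Cl\cap B|\le C|B|L^2\theta^2$.
\end{fact}

Part (d) follows from (a) by grouping $q$ sites scale by scale, since both exponents are less than $2$; see \cite{K86} and \cite[Section 4.2]{GPS}. Part (e) follows from (a)--(c), which bound the covariance of $\{0\in\Cl\}$ and $\{y\in\Cl\}$ by $C\pi_1(|y|\wedge L)^2e^{-c|y|/L}$.

By FKG, the maximum in the definition of $\kappa$ is supermultiplicative, so it is at most $e^{-\kappa n}$. Parts (a) and (b) give $\kappa\asymp1/L$. Moreover, for two boxes of side $L$ whose levels differ by $h$,
\begin{equation}\label{boxbox}
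P_p(\text{a closed path joins the two boxes})\le Ce^{-\kappa h}.
\end{equation}
To see this, call the probability $w$ and assume $h\ge10L$. Glue $k$ translates of the event by closed circuits around the boxes. FKG and RSW give $(cw)^k\le CL^4e^{-\kappa(kh-3L)}$. Now take $k$th roots and let $k\to\infty$.

Fix a small $\varepsilon_0>0$ for use in Peierls arguments. Suppose that the tiles of a square tiling are marked, each with probability at least $1-\varepsilon_0$ and with a bounded range of dependence. Consider a rectangle of tiles with both sides of order $M$. Outside an event of probability $Ce^{-cM}$, every chain of touching tiles in it with diameter of order $M$ contains at least $cM$ marked tiles. By Menger's theorem, the rectangle is then crossed by $cM$ disjoint chains of side-adjacent marked tiles \cite{GK,LSS}.

Finally, let $\pi(y)$ be the total conductance at $y$, so that $\pi(y)\asymp e^{by_1}$ on $\Cl$ when $b\le b_c$. For a finite set $\Omega$, let $\pi(y)g_\Omega(x,y)$ be the expected number of visits to $y$ before leaving $\Omega$, for the walk started at $x$.

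\begin{fact}\label{green}
Let $x\in\Cl\cap\Omega$ and $g=g_\Omega(x,\cdot)$.

{\rm (a)} $\En_b(g,\varphi)=\varphi(x)$ for every $\varphi$ that vanishes off $\Omega$.

{\rm (b)} If $g(y)>0$, then $y$ is joined to $x$ by an open path on which $g\ge g(y)$. If $y$ is connected to $\Omega^c$, then it is joined to $\Omega^c$ by an open path on which $g\le g(y)$.

{\rm (c)} Let $\chi=1$ on $A\subset\Omega$ and $\chi=0$ off $\Omega$. The probability of visiting $A$ before leaving $\Omega$ is at most $\En_b(\chi)$ times the maximum of $g$ on the inner boundary of $A$.
\end{fact}

Here (b) is the maximum principle, and (c) is (a) applied to the equilibrium potential of $A$. See \cite{LP} for background.

\section{Resistances at criticality}\label{critical}
\begin{fact}[{\cite[Theorem 1.1 and Corollary 1.2]{DMMY}}]\label{dmmy}
There is a sequence $\rho(n)=n^{\zeta+o(1)}$ with the following property. At $p=\half$, for each $j$, the cluster of $Q$ with the $j$th largest diameter, equipped with the metric $R_Q/\rho(n)$ and the map $x\mapsto x/n$, converges in law to a compact metric space with a continuous map into the unit square. The topology is the Gromov--Hausdorff topology with uniform convergence of the maps.
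\end{fact}

We need only tightness. Fix $\eta,\varepsilon>0$. By RSW and BK, the number of clusters of $Q$ with diameter at least $\eta n$ is tight. Hence there is $A$ such that, for every $n$ and with $P_{1/2}$--probability at least $1-\varepsilon$, there are at most $A$ such clusters and they all satisfy:
\begin{itemize}
\item[(C1)] the $R_Q$--diameter is at most $A\rho(n)$;
\item[(C2)] $R_Q(x,y)\ge\rho(n)/A$ whenever $|x-y|\ge\eta n$;
\item[(C3)] for a given $\eta'>0$, the cluster is covered by $N=N(\eta,\eta',\varepsilon)$ sets of $R_Q$--diameter at most $\eta'\rho(n)$.
\end{itemize}
These imply, for a constant $A'=A'(\eta,\varepsilon)$:
\begin{itemize}
\item[(C4)] the conductance in $Q$ between any two sets at distance at least $\eta n$ is at most $A'/\rho(n)$.
\end{itemize}
Indeed, take $\eta'=1/(16A)$. In each covering set that meets the first set, choose a point $x$ of the intersection. Choose points $y$ for the second set in the same way. The potential $u$ with $u(x)=1$ and $u(y)=0$ has energy at most $A/\rho(n)$, so by (\ref{osc}) it varies by at most $\frac14$ on each covering set. Let $u_{xy}$ be $2u-\half$, truncated to $[0,1]$. Then $\max_x\min_yu_{xy}$ equals $1$ on the first set and $0$ on the second. Its energy is at most $4N^2A/\rho(n)$ per cluster.

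We measure resistances from above by $\Delta$ and from below by $1/K$, where
\begin{align*}
\Delta(Q)&=\sum_{F}\ \max_{x,y\in F}R_{2Q}(x,y),\\
K(Q)&=\min\{\En(\chi):\ \chi=1\text{ on }\half Q,\ \chi=0\text{ off }\tfrac34Q\}.
\end{align*}
The sum is over the clusters $F$ of $Q$ with diameter at least $n/10$. The minimizer for $K(Q)$ is called the {\bf cutoff} of $Q$.

Let $\gamma$ be a connected open set of diameter at least $m$. Each site of $\gamma$ lies in the central half of a grid box $S$ of side $m$. Its cluster in $S$ contains its open neighbors and has diameter at least $m/4$. Chaining these clusters gives, for $x,y\in\gamma$,
\begin{equation}\label{chain}
R_{\{z:\ {\rm dist}(z,\gamma)\le2m\}}(x,y)\le\sum_{S\cap\gamma\ne\emptyset}\Delta(S).
\end{equation}
The same argument with grid boxes inside $Q$ gives, for $m\le n/8$,
\begin{equation}\label{subadd}
\Delta(Q)\le\sum_{S\subset Q}\Delta(S).
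\end{equation}
Each cluster of an $S$ is used only once here, because it lies in a single cluster of $Q$.

\begin{lemma}\label{reg}
There is $a>0$ such that $c(n/m)^a\le\rho(n)/\rho(m)\le C(n/m)^{1/a}$ for $m\le n$.
\end{lemma}
\begin{proof}
Work at $p=\half$ and let $n=Mm$, $M\ge8$. With probability at least $c$, the box $Q$ has a cluster of diameter at least $n/10$. Applying (C2) to $2Q$ and (C1) to the boxes in (\ref{subadd}), we get $\rho(2Mm)\le C_M\rho(m)$.

Next, mark a tile $\tau$ of side $m/2$ if $K(2\tau)\le A/\rho(m)$. By (C4), this has probability at least $1-\varepsilon_0$ for a suitable $A$. With probability tending to $1$ as $M\to\infty$, every open path in $Q$ of diameter at least $n/10$ meets $cM$ marked tiles at mutual distances at least $m$. It therefore contains $cM$ points at mutual resistance at least $\rho(m)/A$. If $\rho(m)>\rho(n)/2$, this contradicts (C3) for large $M$. So $\rho(Mm)\ge2\rho(m)$ for all $M\ge M_0$ and all $m$.

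The two inequalities give $\rho(2m)\asymp\rho(m)$, and the lemma follows by iteration.
\end{proof}

\begin{lemma}\label{amplify}
For any $p$, if $P_p(K(S)>k)\le\varepsilon_0$ for boxes $S$ of side $m$, then
\[
P_p(K(Q)>Ck)\le Ce^{-cn/m}\qquad\text{for all }n\ge m.
\]
\end{lemma}
\begin{proof}
We may assume that $n/m$ is large. Mark a tile $\tau$ of side $m/2$ if $K(2\tau)\le k$. Put $d(\tau)=0$ if $\tau$ meets $\half Q$. Otherwise let $d(\tau)$ be the least number of marked tiles in a chain from $\half Q$ to $\tau$, not counting tiles that meet $\half Q$. Outside an event of probability $Ce^{-cn/m}$, we have $d\ge J=\lceil cn/m\rceil$ off $\frac58Q$.

For $0\le j<J$, a tile that touches $\{d\le j\}$ from outside is marked and has $d=j+1$. Let $f_j$ be the maximum of the indicator of $\{d\le j\}$ and the cutoffs of the boxes $2\tau$ for these tiles. Each marked tile is used for at most one $j$, and the boxes $2\tau$ have bounded overlap. Hence $f=J^{-1}\sum_jf_j$ is admissible for $K(Q)$, and $\En(f)\le CJ^{-2}(n/m)^2k\le Ck$.
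\end{proof}

\section{Resistances below the correlation length}\label{below}
\begin{prop}\label{stable}
{\rm (a)} For $q\ge1$, $n\le L$ and $t\in[\half,p]$, we have $\|\Delta(Q)\|_q\le C_q\rho(n)$ under $P_t$.

{\rm (b)} There are constants $\delta>0$ and $A$ such that $P_p(K(Q)>A/\rho(n))\le\varepsilon_0$ for $n_0\le n\le\max(\delta L,n_0)$.
\end{prop}

Both parts use the following construction. Take the standard monotone coupling $(\omega_t)$ and let $t$ {\em decrease} from $p$ to $\half$. Each open site closes at rate $1/t\le2$. So if a cost $F(z,t)\ge0$ is determined by the process before $z$ closes, then
\begin{equation}\label{rate}
E\sum_{\text{closings}}F(z,t)\le2\int_{1/2}^pE\sum_{z\text{ open}}F(z,t)\,dt .
\end{equation}
Fix $Q$ of side $n\le L$, and put $\lambda=(n/L)^{1/2}$ and $r_0=2^{-12}n$. Only closings in $2Q$ will matter.

Call $z$ {\bf $r$--pivotal} if two distinct clusters of $\Lambda_r(z)\setminus\{z\}$ contain a neighbor of $z$ and reach distance $r$ from $z$. Such a site has four arms. By convention, all sites are $1$--pivotal. Let $s(z)$ be the first scale $s\ge2$ at which $z$ is not $s$--pivotal.

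Let $N_r$ be the largest number of $r$--pivotal sites in a box of side $8r$ within $4Q$. A maximum of $k$ variables has $L^q$--norm at most $k^{1/q}$ times the largest of their norms. So Fact \ref{perc}(c,d), used with $q\ge8$, gives for every $q$ and $r\le r_0$
\begin{equation}\label{Nr}
(p-\half)\|N_r\|_q\le C_q\lambda\,(r/n)^{1/4}.
\end{equation}

Next define
\[
\Delta^*_r=1+\sum_{n_0\le m\le r}\max\{\Delta(S):S\subset4Q\text{ is a grid box of side }m\}.
\]
If $q\ge4/a$, $u\ge1$, and $\|\Delta(S)\|_q\le u\rho(m)$ at all scales $m\le r$, then by Lemma \ref{reg}
\begin{equation}\label{Dstar}
\|\Delta^*_r\|_q\le Cu\,(n/r)^{2/q}\rho(r)\le Cu\rho(n).
\end{equation}
We record two deterministic bounds.
\begin{itemize}
\item[(D1)] A connected open subset of $\Lambda_r(z)$ of diameter at least $r$ has resistance diameter at most $C\Delta_r^*$ in $\Lambda_{4r}(z)$.
\item[(D2)] Two neighbors of $z$ that are connected in $\Lambda_r(z)\setminus\{z\}$ have resistance at most $C\Delta_r^*$ in $\Lambda_{4r}(z)\setminus\{z\}$.
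\end{itemize}
The first is (\ref{chain}). For the second, repeat the chaining, but cover a site of the path at distance $d$ from $z$ by a grid box $S$ of side between $d/16$ and $d/8$. Then $z\notin2S$, and boundedly many boxes of each side are used. The part of the path at bounded distance from $z$ costs a constant.

To avoid boundary effects we use {\bf moving boxes}. A moving box starts as $Q$, $\half Q$ or $\frac34Q$, and is either growing or shrinking. Suppose that $z$ closes, $s=s(z)\le r_0$, and $\Lambda_{4s}(z)$ meets both the box and its complement. Then we move all sides of the box by $10s$, so that $\Lambda_{4s}(z)$ lies inside a growing box, or outside a shrinking one.

We stop and declare {\bf failure} if an $r_0$--pivotal site of $2Q$ closes, or if the total displacement of a moving box exceeds $n/100$. The first event has probability at most $C\lambda$. At any time, at most $C(n/s)N_{s/2}$ sites can cause a move of size $10s$. By (\ref{rate}) and (\ref{Nr}), the expected displacement is at most
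\[
C\sum_s s\cdot\frac ns\cdot\lambda(s/n)^{1/4}\le C\lambda n .
\]
Thus failure has probability at most $C\lambda$.

\begin{proof}[Proof of Proposition \ref{stable}(a)]
Fix $q\ge\max(2,4/a)$ and a small $\delta$, to be chosen. Let $u$ be the maximum of $1$ and of the ratios $\|\Delta(Q)\|_q/\rho(n)$ over $n\le\delta L$ and $t\in[\half,p]$. It is finite, and we must bound it by a constant.

Let $n\le\delta L$. In $\omega_p$, choose $x,y$ in a common cluster of $Q$, with $|x-y|\ge n/20$, so as to maximize $R_{2Q}(x,y)$. Every cluster counted in $\Delta(Q)$ contributes at most $3R_{2Q}(x,y)$, and the number of these clusters is tight.

Run the closing process with a growing box $I$ started at $Q$. We keep $x$ and $y$ connected in $I$ as follows. Suppose that $z$ closes, $s=s(z)$, and $x$ is connected to $z$ within $\Lambda_s(z)$. Since $y$ is far away, some cluster of $\Lambda_s(z)\setminus\{z\}$ adjacent to $z$ reaches distance $s$. This cluster is unique by the definition of $s$. Move $x$ to a neighbor of $z$ in it, and treat $y$ in the same way. If a simple path from $x$ to $y$ in $I$ now passes through $z$, then its sites before and after $z$ both belong to this unique cluster. So closing $z$ does not disconnect $x$ from $y$ in $I$.

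A move of $x$ at scale $s$ has length at most $2s$. By (D1), the old and new positions have resistance at most $C\Delta^*_s$ in $\omega_t\cap2Q$, hence also in $\omega_p\cap2Q$. At most $N_{s/2}$ sites can cause such a move. By (\ref{rate})--(\ref{Dstar}), the moves have expected total length at most $C\lambda n$ and expected total resistance at most $C\lambda u\rho(n)$. We also declare failure if their total length exceeds $n/100$.

If there is no failure, the final points are connected in $\omega_{1/2}\cap2Q$ and are at distance at least $n/40$. Their resistance is controlled by (C1). Therefore, for every $\varepsilon>0$,
\[
P_p\Big(\Delta(Q)>C_\varepsilon(1+\lambda^{1/2}u)\rho(n)\Big)\le\varepsilon+C\lambda^{1/2}.
\]
The same holds with any $t\in[\half,p]$ in place of $p$. On the exceptional event, use Cauchy--Schwarz and $\|\Delta(Q)\|_2\le u\rho(n)$. We find that for every $\eta>0$, if $\delta\le\delta(\eta)$, then
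\begin{equation}\label{mean}
E\Delta(Q)\le(C_\eta+\eta u)\rho(n).
\end{equation}

Now apply (\ref{subadd}) with $m=n/M\ge n_0$. The summands split into a bounded number of independent families. Rosenthal's inequality, (\ref{mean}) and Lemma \ref{reg} give
\begin{align*}
\|\Delta(Q)\|_q&\le C_q\big(M^2E\Delta(S)+M^{2/q}\|\Delta(S)\|_q\big)\\
&\le\Big(C_{q,M,\eta}+C_q\big(M^2\eta+M^{2/q-a}\big)u\Big)\rho(n).
\end{align*}
Choose $M$ large, and then $\eta$ and $\delta$ small, so that the coefficient of $u$ is at most $\half$. The scales $n<Mn_0$ are trivial, so $u\le C_q$. The scales between $\delta L$ and $L$ follow from (\ref{subadd}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}(b)]
Let $A'$ be the constant in (C4) for $\eta=1/10$ and $\varepsilon=\varepsilon_0/2$. Take $A\ge2A'$ so large that the claim is trivial at bounded scales. We argue by induction on the scale.

Suppose that the claim holds at all scales less than $n$. By monotonicity it then holds at those scales under $P_t$, $t\le p$. Let $S$ have side $r<n$. Lemmas \ref{amplify} and \ref{reg} give
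\[
P_t\big(K(S)>CM^{1/a}/\rho(r)\big)\le Ce^{-cM}\qquad\text{for }M\le r/n_0,
\]
and $K(S)\le Cr^2$ always. Hence $\|K(S)\|_q\le C_q/\rho(r)$. Let $K^*_r$ be the maximum of $K(S)$ over grid boxes of side $r$ in $4Q$, and let $K^*_r=1$ for $r<n_0$. Then
\begin{equation}\label{Kstar}
\|K_r^*\|_q\le C_q(n/r)^{2/q}/\rho(r).
\end{equation}
The constants depend on $A$, but not on $\delta$.

Run the closing process with a growing box $I$ started at $\half Q$ and a shrinking box $O$ started at $\frac34Q$. Let ${\cal R}_t$ be the resistance in $\omega_t$ between $I$ and $O^c$. Then ${\cal R}_p=1/K(Q)$, which we may assume is finite. Moving the boxes does not increase ${\cal R}_t$. Neither does closing a site $z$ for which $\Lambda_{4s(z)}(z)$ lies in $I$ or in $O^c$.

In the remaining case, $\Lambda_{4s}(z)\subset O\setminus I$, where $s=s(z)$. Let $i$ be the unit current just before $z$ closes. For $2\le r\le s$, partition the open neighbors of $z$ according to their clusters in $\Lambda_r(z)\setminus\{z\}$. For $r=1$, use the partition into singletons. Let $J(F)$ be the net current from $z$ into the class $F$.

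If the cluster of $F$ does not reach distance $r$, then $J(F)=0$ by conservation. Since the currents out of $z$ sum to zero, all the $J(F)$ vanish at $r=s$. In general,
\[
J(F)^2\le CK_r^*\,\En(i;\Lambda_r(z)).
\]
This is trivial for $r<n_0$. Otherwise, take a grid box of side $r$ that has $z$ and its neighbors in its central half. Pair $i$ with the gradient of its cutoff over the edges of the cluster of $F$. The result is $\pm J(F)$, and Cauchy--Schwarz gives the bound.

Choose representatives of the classes recursively. A class at scale $2r$ inherits the representative of one of its subclasses, one with $J\ne0$ if possible. For every other subclass $F$ with $J(F)\ne0$, send the current $J(F)$ from the inherited representative to that of $F$, using (D2). Such a transfer occurs only if $z$ is $r$--pivotal, and there are at most five transfers in all. By telescoping, they deliver to each neighbor of $z$ exactly the current it received from $z$.

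We obtain a unit flow that avoids $z$. It differs from $i$ by a circulation, and circulations are orthogonal to $i$. By Thomson's principle, closing $z$ increases ${\cal R}_t$ by at most
\[
C\sum_{r<r_0}{\bf 1}\{z\text{ is $r$--pivotal}\}\,\Delta^*_{2r}K_r^*\,\En(i;\Lambda_r(z)).
\]
Summed over $z$, this is at most $C{\cal R}_t\sum_rN_r\Delta^*_{2r}K^*_r$, since $\En(i)={\cal R}_t$.

Now use (\ref{rate})--(\ref{Dstar}), part (a), (\ref{Kstar}) and H\"older's inequality, with a large fixed $q\ge32$. The expected total increase of $\log{\cal R}_t$ is at most
\[
C\lambda\sum_r(r/n)^{1/4-4/q}\le C\lambda .
\]
So with probability at least $1-C\lambda$, there is no failure and ${\cal R}_{1/2}\le2{\cal R}_p$. The final sets $I$ and $O^c$ are at distance at least $n/10$. By (C4),
\[
P_p\big(K(Q)>2A'/\rho(n)\big)\le\varepsilon_0/2+C\delta^{1/2}.
\]
For small $\delta$, this completes the induction.
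\end{proof}

\section{Renormalization}\label{renorm}
From now on $\rho$ stands for $\rho(L)$. Divide a box $Q$ into $64$ horizontal strips, and also into $64$ vertical strips. Let $A_1$ be a large constant.

\begin{defn}
The box $Q$ is {\bf good} if
\\(A) $K(Q)\le A_1/\rho$;
\\(B) $Q$ contains no closed path of diameter at least $n/64$;
\\(C) for every function $u$, each strip is crossed lengthwise by an open path on which the oscillation of $u$ is at most $\big(A_1\rho\,\En(u;\frac98Q)\big)^{1/2}$.
\end{defn}

Goodness depends only on the sites of $2Q$. We call the union of the paths in (C) the {\bf net} of $Q$ for $u$. By planarity, the net is connected and meets every open path in $Q$ of diameter at least $n/16$. The oscillation of $u$ on it is at most $C(\rho\,\En(u;\frac98Q))^{1/2}$. If two good boxes have sides within a factor of two and overlap in a box of one eighth of the larger side, then their nets meet.

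\begin{lemma}\label{good}
For $n\ge L$, $P_p(Q\text{ is not good})\le Ce^{-cn/L}$.
\end{lemma}
\begin{proof}
For (A), combine Proposition \ref{stable}(b) with Lemmas \ref{reg} and \ref{amplify}. For (B), use Fact \ref{perc}(b).

For (C), take tiles of side $k$, a large constant multiple of $L$. We may assume that $n/k$ is large. Mark $\tau$ if an open circuit in $2\tau$ surrounds it and $\Delta(4\tau)\le A\rho$. By Fact \ref{perc}(b), (\ref{subadd}) and Proposition \ref{stable}(a), this has probability at least $1-\varepsilon_0$ for suitable $k/L$ and $A$. Circuits of side-adjacent marked tiles meet. By (\ref{osc}), the oscillation of $u$ on the circuit of $\tau$ is at most $(A\rho\,\En(u;8\tau))^{1/2}$.

Outside an event of probability $Ce^{-cn/k}$, the middle half of each strip is crossed by $cn/k$ disjoint chains of marked tiles. By Cauchy--Schwarz, the sum of $\En(u;8\tau)^{1/2}$ over all these tiles is at most $C(n/k)\En(u;\frac98Q)^{1/2}$. So along one of the chains the sum is at most $C\En(u;\frac98Q)^{1/2}$, and its circuits contain the required path.
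\end{proof}

\begin{proof}[Proof of Theorem \ref{cond}]
In the equilateral embedding of the lattice, $\sigma(p)$ is the almost sure limit of the left--right conductance of a large square, and $D\asymp\sigma/\theta$ \cite{DFGW,Fag}. Cover both midlines of the square by a bounded number of overlapping boxes, whose side is a small fixed fraction of that of the square. With probability tending to one, all of them are good.

Let $u$ be the unit potential, extended by constants to the left and to the right. Following the nets along the horizontal midline gives $1\le C\rho\,\En(u)$. For the opposite bound, arrange that the central halves of the boxes cover the vertical midline. The maximum of their cutoffs and the indicator of the left half of the square has energy at most $C/\rho$.
\end{proof}

\section{A bound for escaping from a trap}\label{traps}
Until Section \ref{zero} we assume $b<b_c$. Let $\ell$ be the least power of two above $K_1(L+1/b)$, where $K_1$ is a large constant fixed in Sections \ref{apriori} and \ref{upper}. Since $b_c\asymp1/L$,
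\[
1\le b\ell\le C .
\]
Tile the plane by boxes $B$ of side $\ell/2$. For a tile $B$, let $o$ be the level of its center, let $Q_s$ be the concentric box of side $s$, and let $Q_s^+=Q_s+(3s/4,0)$.

Let $s(B)$ be the least scale $s\ge\ell$ such that $Q_{s'}$ and $Q_{s'}^+$ are good for all $s'\ge s$. It is almost surely finite. Call $B$ {\bf regular} if $s(B)=\ell$. For $s>\ell$, the event $\{s(B)=s\}$ is contained in
\[
F_s=\{Q_{s/2}\text{ or }Q^+_{s/2}\text{ is not good}\},\qquad P_p(F_s)\le Ce^{-cs/L}.
\]

An {\bf arch} of height $h$ is a closed self-avoiding path with a site that is at least $h$ levels above both endpoints. Let $H_s\ge0$ be the largest height of an arch in $Q_s$, and put
\[
W_s=\rho+e^{bH_s}\sum_S\Delta(S),
\]
where $S$ ranges over the grid boxes of side $L$ that meet $Q_s$. Both $F_s$ and $W_s$ are determined by the sites of $Q_{2s}$.

\begin{lemma}\label{escape}
Let $u$ have finite support.

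{\rm (a)} If $B$ is regular and $\gamma$ is an open path from $B$ to the complement of $Q_\ell$, then
\[
e^{bo}\min_\gamma u^2\le C\rho\sum_{j\ge0}e^{-c2^j}\En_b(u;Q_{2^{j+2}\ell}).
\]

{\rm (b)} For every tile $B$ and every $y\in B\cap\Cl$, we have $e^{by_1}u(y)^2\le CW_{s(B)}\En_b(u)$.
\end{lemma}
\begin{proof}
Let $s=s(B)$. Consecutive nets of the boxes $Q_s,Q_s^+,Q_{2s}^+,Q_{4s}^+,\ldots$ meet, and $u$ vanishes on all but finitely many of them. The box $\frac98Q^+_{2^js}$ lies in $Q_{2^{j+2}s}$, and above level $o+2^js/8$. Since $bs\ge1$, on the net of $Q_s^+$ we have
\begin{equation}\label{forward}
|u|\le C(\rho e^{-bo})^{1/2}\sum_{j\ge0}e^{-2^j/16}\,\En_b(u;Q_{2^{j+2}s})^{1/2}.
\end{equation}
In (a), the path $\gamma$ meets the net of $Q_\ell$, and all conductances in $2Q_\ell$ are of order $e^{bo}$. So (a) follows from (\ref{forward}) and Cauchy--Schwarz.

For (b), let $U$ be the part of $Q_s$ at levels at least $y_1-H_s-1$. Its front is its side of highest level, and its back is the opposite side. We claim that $y$ is connected in $U$ to the front. If not, a closed self-avoiding path in $U$ separates $y$ from the front. It is not a circuit, since $y\in\Cl$, so its endpoints lie on the boundary of $U$. It crosses the straight segment from $y$ to the front, and its diameter is less than $s/64$. Hence both endpoints lie on the back. It is then an arch of height greater than $H_s$, a contradiction.

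The resulting open path meets the net of $Q_s^+$. Within distance $2L$ of it, all conductances are at least $ce^{b(y_1-H_s)}$, because $bL\le C$. Now (\ref{osc}), (\ref{chain}) and (\ref{forward}) give (b).
\end{proof}

\begin{lemma}\label{arch}
If $b\le(1-\varepsilon)b_c$, then $\|W_s\|_{1+\varepsilon/2}\le C_\varepsilon\,\rho\,(s/L)^8$.
\end{lemma}
\begin{proof}
Choose tiles of side $L$ containing the top of an arch and its two endpoints. The two halves of the arch are disjoint once the top site is removed. The BK inequality and (\ref{boxbox}) give
\[
P_p(H_s\ge h)\le C(s/L)^6e^{-2\kappa h}.
\]
Since $(1+\varepsilon)b\le(1-\varepsilon^2)2\kappa$, this yields $Ee^{(1+\varepsilon)bH_s}\le C_\varepsilon(s/L)^6$. By Proposition \ref{stable}(a), the sum in $W_s$ has $L^q$--norm at most $C_q\rho(s/L)^2$ for every $q$. Apply H\"older's inequality.
\end{proof}

In particular $EW_{s(B)}<\infty$, by H\"older's inequality and the bound on $P_p(F_s)$.

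\section{An a priori bound on the number of visited tiles}\label{apriori}
In this section and the next, $n$ is a large level, and the terms $O(1)$ and $o(n)$ may depend on $p$ and $b$. Let
\[
\Omega=\{x:\ x_1<n,\ |x|\le n^2\},
\]
and let $T$ be the exit time from $\Omega$. The walk stays put if the origin is closed or isolated. For a box $Q$, let $h(Q)$ be the $\PP$--probability that the walk visits $Q$ before time $T$. This event is independent of the sites of $Q$ that are not on its inner boundary. The expected number of visited tiles is $\Vis=\sum_Bh(B)$, which is finite, and
\begin{equation}\label{enlarge}
\sum_Bh(Q_{4s})\le C(s/\ell)^2\,\Vis .
\end{equation}

\begin{lemma}\label{visits}
If $K_1$ is large, then $\Vis\le C\theta bn+o(n)$.
\end{lemma}
\begin{proof}
By independence and (\ref{enlarge}), the irregular tiles contribute at most
\[
\sum_{s>\ell}P_p(F_s)\sum_Bh(Q_{4s})\le C\,\Vis\sum_{s>\ell}(s/\ell)^2e^{-cs/L}\le\Vis/2,
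\]
if $K_1$ is large. The event $\{0\notin\Cl\}$ contributes $O(1)$, since finite clusters have finite mean size. So do the tiles with $0\in Q_\ell$.

Fix a configuration with $0\in\Cl$. Let $\Omega'\supset\Omega$ be a finite set that contains $Q_\ell$ for every tile meeting $\Omega$. Put $V=g_{\Omega'}(0,\cdot)$ and
\[
\alpha=n^{-4}e^{-bn},\qquad f=\sqrt{V+\alpha}-\sqrt\alpha .
\]
We use the inequality $(\sqrt x-\sqrt y)^2\le\frac14(x-y)(\log x-\log y)$. Together with Fact \ref{green}(a), it gives
\begin{equation}\label{entropy}
4\En_b(f)\le\En_b\big(V,\log(1+V/\alpha)\big)=\log(1+V(0)/\alpha).
\end{equation}
Since $\En_b(V)=V(0)$, Lemma \ref{escape}(b) gives $V(0)\le CW_{s(B_0)}$, where $B_0$ is the tile of the origin. This bound is integrable and does not depend on $n$. So
\[
E[\En_b(f);0\in\Cl]\le\theta bn/4+o(n).
\]

Let $B$ be a regular tile that meets $\Omega$, with $0\notin Q_\ell$, and let $V_B=\max_BV$. Apply Fact \ref{green}(c) with the cutoff of $Q_\ell$. The quenched probability of visiting $B$ before time $T$ is then at most $Ce^{bo}V_B/\rho$.

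If $V_B>0$, Fact \ref{green}(b) gives a path from $B$ to the origin on which $V\ge V_B$, and hence $f^2\ge(V_B-\alpha)/2$. Apply Lemma \ref{escape}(a) to $f$ and sum over $B$. Each edge lies in at most $C4^j$ of the boxes $Q_{2^{j+2}\ell}$, so
\[
\sum_B\frac{e^{bo}V_B}\rho\le C\En_b(f)+\frac\alpha\rho\sum_Be^{bo}\le C\En_b(f)+O(1).
\]
Taking expectations completes the proof.
\end{proof}

\section{The lower bound on the speed}\label{lower}
Assume that $b\le(1-\varepsilon)b_c$.

\begin{lemma}\label{time}
$\EE[T\mid0\in\Cl]\le C_\varepsilon\,\theta\rho\,n/b+o(n)$.
\end{lemma}
\begin{proof}
Let $M(B)$ be the number of sites of $B$ with an open arm to distance $L$. It is at least $|B\cap\Cl|$, and it is determined by interior sites of $Q_\ell$. By Fact \ref{perc}, $\|M(B)\|_q\le C_q\ell^2\theta$.

Let $y\in B\cap\Cl$. Lemma \ref{escape}(b), applied to $g_\Omega(y,\cdot)$, gives for every $x$
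\begin{equation}\label{crude}
\pi(y)g_\Omega(x,y)\le\pi(y)g_\Omega(y,y)\le CW_{s(B)}.
\end{equation}

If $B$ is regular and $x\in\Cl$ lies on the inner boundary of $Q_\ell$, we can do better. Put $w=g_\Omega(x,y)$ and $u=\min(g_\Omega(x,\cdot),w)$, and assume $w>0$. By Fact \ref{green}(a), $\En_b(u)\le\En_b(g_\Omega(x,\cdot),u)=w$. By Fact \ref{green}(b), $u=w$ on a path from $y$ to $x$. This path meets the net of $Q_\ell$, so the proof of Lemma \ref{escape}(a) applies and gives $e^{bo}w^2\le C\rho w$. That is,
\begin{equation}\label{fine}
\pi(y)g_\Omega(x,y)\le C\rho .
\end{equation}

Suppose that $0\notin Q_\ell$, and use the strong Markov property at the first visit to $Q_\ell$. By (\ref{crude}), (\ref{fine}) and independence, the expected time spent in $B$ before $T$, on the event $\{0\in\Cl\}$, is at most
\[
C\rho\,h(Q_\ell)\,EM(B)+C\sum_{s>\ell}h(Q_{4s})\,E\big[M(B)W_s;F_s\big].
\]
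By H\"older's inequality and Lemma \ref{arch}, the last expectation is at most
\[
C_\varepsilon\ell^2\theta\rho\,(s/L)^8e^{-c_\varepsilon s/L}.
\]
The boundedly many tiles with $0\in Q_\ell$ contribute $O(1)$, by (\ref{crude}). Summing over $B$ with (\ref{enlarge}), we get
\[
\EE[T;0\in\Cl]\le C_\varepsilon\ell^2\theta\rho\,\Vis+O(1).
\]
Now use Lemma \ref{visits} and $\ell\le C/b$, and divide by $\theta$.
\end{proof}

Let $T_n$ be the hitting time of level $n$. If $T<n^2$, then $T=T_n$. Hence
\begin{equation}\label{markov}
\PP(T_n>t\mid0\in\Cl)\le\EE[T\mid0\in\Cl]/t\qquad\text{for }t<n^2 .
\end{equation}
It remains to show that the speed exists.

By (\ref{markov}) and Borel--Cantelli, $T_{2^j}\le4^j$ for all large $j$. By reversibility, the walk started at $x$ is at $y$ at a given time with quenched probability at most
\begin{equation}\label{rev}
\pi(y)/\pi(x)\le Ce^{b(y_1-x_1)}.
\end{equation}
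A union bound over sites and times shows that, for large $j$, the walk stays above level $2^{j-1}$ between $T_{2^j}$ and $T_{2^{j+1}}$. So $X_t\to\infty$ almost surely.

We now use regenerations, as in \cite{BGP,SZ}. Realize $Z$ as the successful moves of a walk that attempts the step $e$ with probability proportional to $e^{be_1/2}$, and moves only if the target is open. Call $k\ge1$ a {\bf regeneration level} if the first attempted site at level $k$ is open, and from there the level tends to infinity with no attempt below level $k$.

At that first attempt, the half-plane $\{x_1\ge k\}$ is unexplored, and the event just described uses only this half-plane and the later attempts. It is therefore independent of the past, with a probability $q_0$ that does not depend on $k$. Also $q_0>0$. Indeed, on $\{0\in\Cl\}$ there is a time at which the walk is at level $1$ and after which it never attempts a lower level, and we can apply the Markov property and translation invariance.

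The renewal argument of \cite{SZ} now shows that there are infinitely many regeneration levels, and that the pieces of the path between them are i.i.d. The gaps between these levels have finite mean, since each level that is attempted is a regeneration level with probability $q_0$. Thus $T_n/n$ converges almost surely to a constant $1/v\le\infty$, and $X_t/t\to v$. By Lemma \ref{time}, (\ref{markov}) and Theorem \ref{cond},
\[
v\ge c_\varepsilon\,\frac b{\theta\rho}\asymp c_\varepsilon\, bD .
\]

\section{The upper bound on the speed}\label{upper}
Call a tile $B$ {\bf slow} if $Q_\ell$ and $Q_{4\ell}$ are good, and at least $\theta|B|/2$ sites of $B$ are connected to the complement of $Q_{4\ell}$. These events have a bounded range of dependence. By Lemma \ref{good} and Fact \ref{perc}(e), each has probability at least $1-\varepsilon_0$ if $K_1$ is large.

\begin{lemma}\label{slow}
If $B$ is slow and $x\in B\cap\Cl$, then the quenched mean exit time from $Q_{4\ell}$, starting at $x$, is at least $c\ell^2\theta\rho$.
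\end{lemma}
\begin{proof}
We use Moser's logarithmic estimate \cite{Moser}. Let $g=g_{Q_{4\ell}}(x,\cdot)$, and let $\chi$ be the cutoff of $Q_{4\ell}$. Then $\chi=1$ on $Q_{2\ell}$ and $\En_b(\chi)\le Ce^{bo}/\rho$. By Fact \ref{green}(b,c), some open path from $x$ to the boundary of $Q_{2\ell}$ has $g\ge c\rho e^{-bo}$ throughout.

For $\eta>0$ put $G=g+\eta$. On every edge $\{y,z\}$,
\[
(G(y)-G(z))\Big(\frac{\chi(y)^2}{G(y)}-\frac{\chi(z)^2}{G(z)}\Big)
=(\chi(y)-\chi(z))^2-G(y)G(z)\Big(\frac{\chi(y)}{G(y)}-\frac{\chi(z)}{G(z)}\Big)^2 .
\]
By Fact \ref{green}(a), the left side has a nonnegative sum against the conductances. Where $\chi=1$, the subtracted term is at least $(\log G(y)-\log G(z))^2$. Hence
\[
\En(\log G;Q_{2\ell})\le Ce^{-bo}\En_b(\chi)\le C/\rho .
\]
So $\log G$ oscillates by at most $C$ on the net of $Q_\ell$ for this function.

Let $y\in B$ be connected to the complement of $Q_{4\ell}$. By Fact \ref{green}(b), some path from $y$ to that complement has $g\le g(y)$ throughout. Both of our paths meet the net. Letting $\eta\to0$, we get $\pi(y)g(y)\ge c\rho$. Now sum over these $y$.
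\end{proof}

By a Peierls argument, almost surely for large $n$, every chain of tiles from the origin to level $n$ contains at least $cn/\ell$ slow tiles. Start an {\bf episode} whenever the walk is in a slow tile and no episode is running. End it when the walk leaves the box $Q_{4\ell}$ of that tile. An episode meets a bounded number of tiles, so at least $cn/\ell$ episodes are completed by time $T_n$.

Given the past, each episode has mean duration at least $c\ell^2\theta\rho$, by Lemma \ref{slow}. Its second moment is bounded by a constant depending only on $\ell$ and $b$. The strong law for martingales gives
\[
\liminf_{n\to\infty}T_n/n\ge c\ell\theta\rho .
\]
Since $\ell\ge1/b$, we conclude that $v\le Cb/(\theta\rho)\le CbD$.

\section{Zero speed region}\label{zero}
Let $b>b_c$. The argument is the dead end construction of \cite{BGP,FH}. In this section constants may depend on $p$, on $b$ and on a small $\eta>0$.

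Choose a site $w$, at a large level $m$, and a radius $r$ with the following properties. Within $\Lambda_r(0)$, the sites $0$ and $w$ are joined by a closed path with probability at least $e^{-(\kappa+\eta)m}$. They are joined there by an open path with probability at least $\theta^2/2\ge e^{-\eta m}$.

Concatenate $k$ translates of these events along three disjoint parallel tubes, closed in the outer two and open in the middle one. Join the far ends of the two closed paths by a closed path of bounded length that avoids the middle tube. By FKG, this dead end occurs with probability at least $ce^{-(2\kappa+3\eta)km}$. Its mouth has bounded size, and its open path ends at a tip $km$ levels higher.

When the walk first hits a level $j$, the higher levels are unexplored. So with conditional probability at least $ce^{-(2\kappa+3\eta)km}$, such a dead end lies just ahead, is joined to the current position by an open path of bounded length, and is entered by the walk.

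The open path has resistance at most $Ce^{-bj}$, and the edges at the mouth have total conductance at most $Ce^{bj}$. Hence the walk reaches the tip before returning to the mouth with probability at least $c$. An excursion from the tip reaches the mouth with probability at most $Ce^{-bkm}$. So with probability at least $c$, the walk spends time at least $ce^{bkm}$ in the dead end.

Take $km=(1-\eta)\log n/(2\kappa+3\eta)+O(1)$. Before $T_n$ we can make $cn/\log n$ trials in disjoint slabs, and each succeeds with conditional probability at least $cn^{\eta-1}$. By Borel--Cantelli,
\[
T_n\ge cn^{(1-\eta)b/(2\kappa+3\eta)}
\]
for all large $n$. The exponent exceeds $1$ when $\eta$ is small, so $\limsup X_t/t\le0$. By (\ref{rev}) and Borel--Cantelli, $X_t\ge-C\log t$ for all large $t$. Hence $X_t/t\to0$, and Theorem \ref{main} is proved. \qed

\end{document}
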